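\documentclass[leqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dive{div}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Rm{Rm}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\dist{dist}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

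\title{Inhomogeneous static solitons with flat toroidal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every flat torus \(T\) of dimension at least three, we construct geodesically complete, static vacuum spacetimes with negative cosmological constant, no horizon, and conformal infinity \(\R\times T\) that are not AdS solitons. For each \(T\), they realise infinitely many topological types. They have negative mass, and are obtained by gluing small Kaluza--Klein bubbles into an AdS soliton in which a long cycle of \(T\) has been filled.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{static soliton} is a complete Riemannian manifold \((M^n,g)\) without boundary, together with a function \(N>0\), such that \(\mathbf g=-N^2dt^2+g\) satisfies
\begin{equation}\label{Eq:Einstein}
\Ric(\mathbf g)=-n\,\mathbf g .
\end{equation}
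Equivalently, the Riemannian metric \(N^2dt^2+g\) satisfies \eqref{Eq:Einstein}. We say that the soliton has \emph{conformal infinity} \((T,g_T)\) if \(M\) is the interior of a compact manifold with boundary \(T\), to which \(N^{-2}g\) extends as a \(C^2\) metric inducing \(g_T\). Our concern is the case where \(T=\R^{n-1}/\Gamma\) is a flat torus.

The basic examples are the \emph{AdS solitons} of Horowitz and Myers \cite{HM}. There is one for each primitive vector of \(\Gamma\), up to sign. It lives on \(\R^2\times T^{n-2}\), the chosen vector being the cycle that bounds a disc, and the translations of \(T\) act on it with cohomogeneity one. These solitons have negative mass, and Horowitz and Myers conjectured that the one given by a shortest vector is the ground state for its boundary conditions; see \cite{BH} for a proof when \(3\le n\le 7\).

The conjecture comes with a uniqueness problem: \emph{is every static soliton with flat toroidal infinity an AdS soliton?} Galloway, Surya and Woolgar \cite{GSW} proved uniqueness under additional hypotheses, among them a convexity condition at infinity. Infinite-dimensional families of static solitons were found by Anderson, Chru\'sciel and Delay \cite{ACD1,ACD2}, but these are obtained by changing the conformal infinity. We know of no earlier construction of a static soliton with flat toroidal infinity other than an AdS soliton.

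We show that the answer is negative for every \(n\ge4\) and every flat torus.

\begin{maintheorem}\label{Thm:Main}
Let \(n\geq 4\), let \(T\) be a flat torus of dimension \(n-1\), and let \(k\ge1\). There are infinitely many pairwise non-isometric static solitons \((M,g,N)\) with conformal infinity \(T\) such that \(M\) is obtained from \(\R^2\times T^{n-2}\) by surgery on \(k\) parallel circles. They satisfy
\[\pi_1(M)\cong\Z^{n-3},\qquad b_2(M)\ge k-1.\]
In particular, none of them is an AdS soliton, and \(T\) is the conformal infinity of static solitons of infinitely many topological types.
\end{maintheorem}

Each surgery is modelled on the Riemannian Schwarzschild--Tangherlini metric \(g_S\) on \(S=\R^2\times S^{n-2}\). The spacetime \(-dt^2+g_S\) is the static Kaluza--Klein bubble. Its sphere \(\{0\}\times S^{n-2}\) is the place where a spatial circle closes off, and is not a horizon. No such model exists for \(n=3\), and we make no claim about that dimension.

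\begin{example}
Let \(T=\R^3/\Z^3\). Every AdS soliton with conformal infinity \(T\) has Euler characteristic zero. Theorem~\ref{Thm:Main} gives five-dimensional static vacuum spacetimes with the same boundary whose time slices have fundamental group \(\Z\) and Euler characteristic \(2k\), for each \(k\geq1\).
\end{example}

The picture behind the construction comes from physics. Aharony, Minwalla and Wiseman \cite{AMW} argued that there are black holes localised at the tip of the AdS soliton, and these were found numerically in \cite{FT}. Our bubbles are related to such objects by exchanging time with a spatial circle. Gluing in small Schwarzschild metrics is an established technique; see \cite{Hintz} for the Lorentzian problem, and \cite{Many} for static solutions with many black holes and positive cosmological constant. Poincar\'e--Einstein metrics with less symmetry than their boundary are constructed in \cite{Delay}.

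A bubble can only be inserted along a circle that is much shorter than the other lengths in the problem, and a given torus \(T\) need not contain one. We produce it by filling a long cycle of \(T\), as in the Einstein Dehn filling of Anderson \cite{Anderson} and Bamler \cite{Bamler}. For fixed \(T\) and \(k\), the solitons of Theorem~\ref{Thm:Main} are thus indexed by a large integer \(\ell\), comparable to the length of the filled cycle. Our second result describes their geometry.

\begin{maintheorem}\label{Thm:Asymptotics}
The spacetimes given by Theorem~\ref{Thm:Main} are geodesically complete and have negative mass. Moreover, as \(\ell\to\infty\):
\begin{enumerate}
\item Outside the \(\ell^{-1}\)-neighbourhood of the core \(\{0\}\times T^{n-2}\), the difference between \(N^2dt^2+g\) and the Riemannian AdS soliton metric tends to zero uniformly;
\item Near each of the \(k\) surgeries, \(\eps^{-2}g\) converges to \(g_S\) in \(C^2\) on compact sets, where \(\eps\) is comparable to \(\ell^{-2}\).
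\end{enumerate}
\end{maintheorem}

We now sketch the proof. When a suitable cycle of length about \(\ell\) is filled, the core of the AdS soliton has one circle of length about \(\ell^{-2}\), and size about \(\ell^{-1}\) in the other directions. Replacing neighbourhoods of \(k\) short circles by copies of \(\eps^2g_S\) gives an approximate solution of \eqref{Eq:Einstein}. We correct it within a class of symmetric metrics, in which the bubbles cannot move.

The main point is to invert the linearised operator. Between the scales \(\ell^{-1}\) and \(1\) the geometry is effectively two-dimensional, so the usual decaying weights are not available there. We use instead an explicit superharmonic function, which bounds the inverse by a small power of \(\ell\) once the two model metrics are known to be non-degenerate. For the AdS soliton this is an ODE problem, since the core collapses. For \(g_S\) it is a linearised black hole uniqueness theorem (compare \cite{Kodama}), which we prove using the conformal change of Agostiniani and Mazzieri \cite{AM}.

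The approximate solution and the function spaces are introduced in \S\ref{Section:SetUp}. Theorems~\ref{Thm:Main} and~\ref{Thm:Asymptotics} are proved in \S\ref{Section:Existence}. Appendices~\ref{Appendix:AdS} and~\ref{Appendix:Schwarzschild} contain the two non-degeneracy results.

\section{Set up of the Gluing Problem}\label{Section:SetUp}

Fix \(n\ge4\), a flat torus \(T=\R^{n-1}/\Gamma\), an integer \(k\ge1\) and a H\"older exponent \(\alpha\in(0,1)\). Put \(d=n-1\geq3\). We work throughout with the Riemannian form of \eqref{Eq:Einstein}.

\begin{notation}
Constants \(c,C>0\) depend only on these data, and never on \(\ell\), which is always assumed large. We write \(a\asymp b\) if \(cb\le a\le Cb\). We fix a smooth function \(\chi:\R\to[0,1]\) with \(\chi=1\) on \((-\infty,1]\) and \(\chi=0\) on \([2,\infty)\). On functions, \(\Delta=\tr\Hess\). The Lichnerowicz Laplacian is \(\Delta_L\), the symmetrised covariant derivative of a one-form is \(\delta^*\), and \(\beta h=-\dive h+\frac12d\tr h\) is the Bianchi operator.
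\end{notation}

We will use the standard identities \cite[Chapter~1]{Besse}
\begin{equation}\label{Eq:Identities}
D\Ric(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad 2\beta\delta^*\zeta=\nabla^*\nabla\zeta-\Ric(\zeta).
\end{equation}
On an Einstein manifold we also have \(\beta\Delta_Lh=(\nabla^*\nabla+\Ric)\beta h\).

\subsection{Filling a long cycle}

The Riemannian AdS soliton is
\begin{equation}\label{Eq:AdS}
\bar g=\frac{dr^2}{F}+F\,d\phi^2+r^2\big(dt^2+d\theta^2+|dx|^2\big),\qquad F=r^2-r^{2-n},
\end{equation}
where \(r\geq1\), \(\phi\in\R/\frac{4\pi}{n}\Z\) and \(x\in\R^{n-3}\). If \(R\) is the distance to \(\{r=1\}\), then \(r^n=\cosh^2(nR/2)\). The metric is smooth in the coordinate \(y=Re^{in\phi/2}\in\R^2\), and agrees with \(|dy|^2+dt^2+d\theta^2+|dx|^2\) up to \(O(R^2)\). On functions of \(R\) and \(x\),
\begin{equation}\label{Eq:Laplacian}
\Delta=\partial_R^2+n\coth(nR)\,\partial_R+r^{-2}\Delta_x .
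\end{equation}
In particular,
\begin{equation}\label{Eq:EndBarrier}
-\Delta r^{1-n}=\big(n-1+(n-1)^2r^{-n}\big)r^{1-n}.
\end{equation}

Let \(e_1,e_2\) be part of a basis of \(\Gamma\), and let \(\Pi\) be the plane that they span. The cycle we fill is \(e=e_2+\ell e_1\). Set \(\lambda=4\pi/(n|e|)\asymp\ell^{-1}\). Choose orthonormal linear coordinates \((\phi,\theta,x)\) on \(\R^{n-1}\), with \(x\in\Pi^\perp\), such that
\[\lambda e=(4\pi/n,0,0),\qquad \lambda e_1=(a,b,0),\quad b>0.\]
The AdS soliton associated to \(e\) is the quotient of \eqref{Eq:AdS} by \(\lambda\Gamma\). We have \(|a|\le C\ell^{-1}\). Since \(4\pi b/n=\lambda^2|e_1\wedge e_2|\), we also have \(b\asymp\ell^{-2}\).

To remove the twist \(a\), put
\[y=e^{i\omega\theta}z,\qquad \omega=\frac{na}{2b}=O(\ell).\]
In the coordinates \((t,\theta,z,x)\), the vector \(\lambda e_1\) acts simply by \(\theta\mapsto\theta+b\). Write \(\xi=(z,x)\in\R^d\) and \(g_0=dt^2+d\theta^2+|d\xi|^2\). Since \(|dy|^2=|dz+i\omega z\,d\theta|^2\), we have
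\begin{equation}\label{Eq:OuterExpansion}
|\xi|^j\,|\partial^j(\bar g-g_0)|\le C_j\,\ell|\xi|\qquad\text{for } |\xi|\le\ell^{-1},\ j\geq0.
\end{equation}

The projection of \(\Gamma\) to \(\Pi^\perp\) is a lattice \(\Lambda_0\), independent of \(\ell\). Fix a lattice \(\Lambda\supset\Lambda_0\) in which \(\Lambda_0\) has index \(k\). It is convenient to solve the equation first on an auxiliary quotient of \eqref{Eq:AdS}, namely
\[W_0=(\R/\Z)_t\times(\R/b\Z)_\theta\times\R^2_z\times(\R^{n-3}/\lambda\Lambda)_x .\]
We return to the lattice \(\lambda\Gamma\) in \S\ref{Subsection:Proofs}. Let \(\G\) be the compact group generated by the translations of \(t\) and of \(\theta\), the rotations of \(z\), and the three involutions
\[t\mapsto-t,\qquad(\theta,z)\mapsto(-\theta,\bar z),\qquad x\mapsto-x.\]
It acts isometrically on \((W_0,\bar g)\), and contains the antipodal map \(\xi\mapsto-\xi\).

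\subsection{The approximate solution}

The Ricci-flat metric on \(S=\R^2\times S^{d-1}\) is
\[g_S=U\,d\tau^2+U^{-1}d\rho^2+\rho^2g_1,\qquad U=1-\rho^{2-d},\]
where \(\rho\ge1\), \(\tau\in\R/\frac{4\pi}{d-2}\Z\), and \(g_1\) is the unit round metric. The function \(\rho\) is smooth on \(S\), and
\begin{equation}\label{Eq:BubbleBarrier}
-\Delta\rho^{-p}=p(d-2-p)\rho^{-p-2}+p^2\rho^{-p-d}.
\end{equation}

Put \(\eps=(d-2)b/4\pi\asymp\ell^{-2}\) and \(\sigma_0=\ell^{-3/2}\). Identify \(\theta=\eps\tau\) and \(|\xi|=\eps\rho\), with \(\xi/|\xi|\) as the coordinate on \(S^{d-1}\). Let \(W\) be obtained from \(W_0\) by replacing \(\{|\xi|\le2\sigma_0\}\) with the corresponding subset of \((\R/\Z)\times S\). Then \(\G\) acts on \(W\), and \(\xi\), \(R=|z|\) and \(r=r(R)\) are still defined on the new piece. There we set
\[g_\ell=\chi(|\xi|/\sigma_0)\,(dt^2+\eps^2g_S)+\big(1-\chi(|\xi|/\sigma_0)\big)\,\bar g,\]
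and elsewhere \(g_\ell=\bar g\). This metric is \(\G\)-invariant. Both \(\eps/\sigma_0\) and \(\ell\sigma_0\) are \(O(\ell^{-1/2})\), so \eqref{Eq:OuterExpansion} gives
\begin{equation}\label{Eq:Annulus}
\sigma_0^j\,|\partial^j(g_\ell-g_0)|\le C_j\ell^{-1/2}\qquad\text{for }\sigma_0\le|\xi|\le2\sigma_0 .
\end{equation}

\subsection{Weighted spaces}

Define the local scale \(\sigma\) and the weight \(u\) on \(W\) by
\[\sigma=\min\Big\{1,\big(R^2+\dist(x,\lambda\Lambda)^2\big)^{1/2}\Big\},\qquad u=\max\{1,(\ell\sigma)^{-1/2}\}\,r^{1-n}.\]
Near the bubble \(\sigma=|\xi|=\eps\rho\), so \(u\le C\ell^{1/2}\) everywhere.

The curvature of \(g_\ell\) satisfies \(|\nabla^j\Rm|\le C_j\sigma^{-2-j}\). Hence the pull-back of \(\sigma(p)^{-2}g_\ell\) by the exponential map at \(p\) has uniformly bounded geometry on a ball of fixed radius. For a tensor \(h\), let \(|h|_{j,\alpha;p}\) be the scale-invariant \(C^{j,\alpha}\) norm of its pull-back to this ball; thus the \(i\)-th derivative contributes \(\sigma(p)^i|\nabla^ih|_{g_\ell}\). The interior Schauder estimates for these norms are uniform in \(p\) and \(\ell\).

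Let \(\X\) and \(\Y\) be the Banach spaces of \(\G\)-invariant symmetric two-tensors on \(W\) with norms
\[\|h\|_\X=\sup_p\frac{|h|_{2,\alpha;p}}{u(p)},\qquad\|f\|_\Y=\sup_p\frac{\sigma(p)^2|f|_{0,\alpha;p}}{u(p)} .\]

\begin{lemma}\label{Lemma:Error}
We have \(\|\Ric(g_\ell)+ng_\ell\|_\Y\le C\ell^{-3/4}\).
\begin{proof}
The tensor vanishes where \(\sigma\geq2\sigma_0\), and equals \(ng_\ell\) where \(\sigma\le\sigma_0\). The latter region contributes at most \(C\sigma_0^2\). In between, the tensor is \(O(\ell^{-1/2}\sigma_0^{-2})\) by \eqref{Eq:Annulus}, while \(u\asymp\ell^{1/4}\).
\end{proof}
\end{lemma}

\section{Existence of the Solitons}\label{Section:Existence}

Let \(P=\Delta_L+2n\), computed with \(g_\ell\), and put \(\gamma=1/10\). We will show that \(P:\X\to\Y\) has an inverse of norm \(O(\ell^\gamma)\). Lemma~\ref{Lemma:Error} leaves enough room to absorb this loss.

\subsection{A supersolution}

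Fix \(c_0>0\) small enough that the ball \(\{|\xi|\le4c_0/\ell\}\) embeds in \(\R^2\times(\R^{n-3}/\lambda\Lambda)\). Define
\[w=\underbrace{\chi(\ell|\xi|/c_0)\,(\ell|\xi|)^{-1/2}}_{w_0}+C_1\ell^\gamma\underbrace{\Big(C_2-\chi(R)(R^2+\ell^{-2})^{\gamma/2}\Big)}_{w_1},\]
where \(w_0\) is extended by zero outside that ball. Put \(\mu=\max\{(\ell\sigma)^{-1/2},(\ell\sigma)^\gamma\}\), and note that \(\mu\geq u\).

\begin{lemma}\label{Lemma:Barrier}
The constants \(C_1,C_2\) can be chosen so that the following hold for all large \(\ell\):
\begin{enumerate}
\item \(w\asymp\max\{(\ell\sigma)^{-1/2},\ell^\gamma\}\) and \(\sigma|\nabla w|+\sigma^2|\nabla^2w|\le Cw\);
\item \(-\Delta w\ge c\,\sigma^{-2}\mu\) on \(\{R\le1\}\);
\item \(-\Delta w+nw\ge c\,\sigma^{-2}\mu\) on \(W\).
\end{enumerate}
\begin{proof}
Statement (1) is immediate if \(C_2\ge2\). On \(\{R\ge1\}\) we have \(w_0=0\) and \(\sigma^{-2}\mu=\ell^\gamma\), and \(\Delta w_1\) is bounded independently of \(C_2\). So (3) holds there for large \(C_2\), and it remains to prove (2).

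First, we claim that
\begin{equation}\label{Eq:w0}
-\Delta w_0\ge c\,\sigma^{-2}(\ell\sigma)^{-1/2}\qquad\text{on }\{|\xi|\le c_0/\ell\}.
\end{equation}
For \(|\xi|\le\sigma_0\) this is \eqref{Eq:BubbleBarrier} with \(p=1/2\). Elsewhere, it follows from the Euclidean identity \(-\Delta|\xi|^{-1/2}=\frac12(d-\frac52)|\xi|^{-5/2}\), since \eqref{Eq:Annulus} and \eqref{Eq:Laplacian} show that the relative error tends to zero.

Next, where \(g_\ell=\bar g\) and \(R\le1\), equation \eqref{Eq:Laplacian} and the inequality \(n\coth(nR)\ge1/R\) give
\begin{equation}\label{Eq:w1}
-\Delta w_1\ge\gamma(R^2+\ell^{-2})^{\gamma/2-2}(\gamma R^2+2\ell^{-2})\ge\gamma^2(R^2+\ell^{-2})^{\gamma/2-1}.
\end{equation}

Outside \(\{|\xi|\le c_0/\ell\}\), we have \(R^2+\ell^{-2}\asymp\sigma^2\) and \(\mu\asymp(\ell\sigma)^\gamma\). So \eqref{Eq:w1} says that \(-\ell^\gamma\Delta w_1\geq c\sigma^{-2}\mu\). In this region \(\Delta w_0\) is \(O(\ell^2)\) and is supported where \(\sigma^{-2}\mu\asymp\ell^2\). It is therefore absorbed if \(C_1\) is large.

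On \(\{|\xi|\le c_0/\ell\}\) we have \(\mu\asymp(\ell\sigma)^{-1/2}\). Where \(|\xi|\geq2\sigma_0\), we add \eqref{Eq:w0} and \eqref{Eq:w1}. Where \(|\xi|\le2\sigma_0\), we have \(\ell^\gamma|\Delta w_1|\le C\ell^2\), whereas the right-hand side of \eqref{Eq:w0} is at least \(c\ell^3\).
\end{proof}
\end{lemma}

\subsection{The linear estimate}

The next two propositions are proved in the appendices.

\begin{prop}\label{Prop:AdS}
Let \(h\) be a smooth solution of \((\Delta_L+2n)h=0\) for the metric \eqref{Eq:AdS}. Assume that \(h\) is invariant under the translations of \(t,\phi,\theta,x\) and the three involutions above, and that \(|h|\le Cr^{1-n}\). Then \(h=0\).
\end{prop}

\begin{prop}\label{Prop:Schwarzschild}
Let \(h\) be a smooth solution of \(\Delta_Lh=0\) on \((S,g_S)\). Assume that \(h\) is invariant under the translations of \(\tau\) and the antipodal map of \(S^{d-1}\), and that \(|h|\le C\rho^{-1/2}\). Then \(h=0\).
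\end{prop}

\begin{theorem}\label{Thm:Linear}
For large \(\ell\), the operator \(P:\X\to\Y\) is invertible and \(\|P^{-1}\|\le C\ell^\gamma\).
\begin{proof}
Put \(\bar w=r^{1-n}w\), so that \(cu\le\bar w\le C\ell^\gamma u\). We will show that
\begin{equation}\label{Eq:C0}
\sup_W|h|/\bar w\le C\|Ph\|_\Y\qquad\text{for all }h\in\X.
\end{equation}
The Schauder estimates then give \(\|h\|_\X\le C\ell^\gamma\|Ph\|_\Y\).

Suppose \eqref{Eq:C0} fails. Then, along a sequence \(\ell\to\infty\), there are tensors \(h\in\X\) with \(\sup|h|/\bar w=1\) and \(\|Ph\|_\Y\to0\). We divide \(W\) into four regions, using constants \(\rho_1,r_1>1\) and \(R_0\in(0,1)\) that are chosen below.

\emph{The bubble, \(\rho\le\rho_1\).} Rescale the metric by \(\eps^{-2}\), and consider the tensors \(\eps^{-2}(\ell\eps)^{1/2}h\). Since \(\ell^\gamma(\ell\eps)^{1/2}\to0\), a subsequence converges in \(C^2\) on compact sets to a \(t\)-independent solution of \(\Delta_Lh_\infty=0\) on \(\R\times S\), with \(|h_\infty|\le C\rho^{-1/2}\). By the symmetry \(t\mapsto-t\), this limit is the sum of a tensor on \(S\) and a multiple of \(dt^2\). The first vanishes by Proposition~\ref{Prop:Schwarzschild}. The coefficient of the second is a decaying harmonic function, so it vanishes too. Thus \(|h|/\bar w\to0\) uniformly on \(\{\rho\le\rho_1\}\), for every fixed \(\rho_1\).

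\emph{The middle region, \(R\ge R_0\) and \(r\le r_1\).} Lift \(\ell^{-\gamma}h\) to the set \(\{R>0\}\) in \eqref{Eq:AdS}, on any compact subset of which it is eventually defined. A subsequence converges in \(C^2\) on compact sets to a solution of \((\Delta_L+2n)h_\infty=0\) with \(|h_\infty|\le Cr^{1-n}\). Being bounded, \(h_\infty\) extends smoothly across the codimension-two submanifold \(\{R=0\}\). It inherits the symmetries in \(\G\). It is also independent of \(x\), because the lattices \(\lambda\Lambda\) become dense. By Proposition~\ref{Prop:AdS}, \(h_\infty=0\). Thus \(|h|/\bar w\to0\) uniformly on this region, for every fixed \(R_0\) and \(r_1\).

\emph{The neck, \(\{R\le R_0\}\setminus\{\rho<\rho_1\}\).} By Kato's inequality, in the weak sense,
\[-\Delta|h|\le|Ph|+C(1+|\Rm|)|h|\le o(1)\,\sigma^{-2}\mu+C(1+|\Rm|)\,w.\]
Where \(\sigma\le2\sigma_0\), we have \(w\asymp\mu\) and \(\sigma^2(1+|\Rm|)\le C(\rho_1^{2-d}+\ell^{-1/2})\). Where \(\sigma\ge2\sigma_0\), the curvature is bounded and \(w\le C\sigma^{-\gamma}\mu\), so the last term is at most \(C\sigma^{2-\gamma}\cdot\sigma^{-2}\mu\). By Lemma~\ref{Lemma:Barrier}(2), we can therefore fix \(\rho_1\) large and \(R_0\) small so that \(|h|-w/4\) is subharmonic on the neck for large \(\ell\). We also arrange that \(r^{n-1}\le2\) there. On the boundary of the neck, \(|h|-w/4<0\) by the first two steps. Hence \(|h|\le w/4\le\bar w/2\) on the neck.

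\emph{The end, \(r\geq r_1\).} The curvature tensor of \(\bar g\) differs from the hyperbolic one by \(O(r^{-n})\). On hyperbolic space, \(Ph=\nabla^*\nabla h-2h+2(\tr h)g\). It follows that
\[-\Delta|h|\le|Ph|+(2+Cr^{-n})|h|\le\big(2+Cr_1^{-n}+o(1)\big)\bar w .\]
For large \(r_1\), the function \(\bar w\) is a constant multiple of \(r^{1-n}\) on the end, so \(-\Delta\bar w\ge3\bar w\) by \eqref{Eq:EndBarrier}. Increasing \(r_1\), we find that \(|h|-\frac56\bar w\) is subharmonic there. It is negative on \(\{r=r_1\}\) and tends to zero at infinity, so \(|h|\le\frac56\bar w\).

Together, the four estimates contradict \(\sup|h|/\bar w=1\). This proves \eqref{Eq:C0}.

It remains to see that \(P\) is onto. For fixed \(\ell\), the metric \(g_\ell\) is smoothly conformally compact and asymptotically hyperbolic. The spaces \(\X\) and \(\Y\) are the \(\G\)-invariant parts of the usual weighted spaces \(C^{2,\alpha}_{n-1}\) and \(C^{0,\alpha}_{n-1}\). By \cite[Theorem~C and Proposition~D]{Lee}, the operator \(P:C^{2,\alpha}_{s}\to C^{0,\alpha}_{s}\) is Fredholm of index zero for \(0<s<n\). For \(s=n-1>n/2\) these spaces lie in \(L^2\), so by self-adjointness the image is the \(L^2\)-orthogonal complement of the kernel. The \(\G\)-average of an element of the kernel vanishes by \eqref{Eq:C0}. Hence each \(f\in\Y\) is orthogonal to the kernel, and averaging a preimage of \(f\) gives a preimage in \(\X\).
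\end{proof}
\end{theorem}

\subsection{The nonlinear problem}

We use the Bianchi gauge, as in \cite{Biquard}. For small \(h\in\X\), put
\[\Phi(h)=\Ric(\hat g)+n\hat g+\delta^*_{\hat g}\big(\beta_{g_\ell}h\big),\qquad\hat g=g_\ell+h.\]

\begin{theorem}\label{Thm:Nonlinear}
For large \(\ell\), there is a smooth \(h\in\X\) with \(\|h\|_\X\le C\ell^{-13/20}\) such that \(\hat g=g_\ell+h\) satisfies \(\Ric(\hat g)=-n\hat g\).
\begin{proof}
By \eqref{Eq:Identities}, we can write \(\Phi(h)=\Phi(0)+\frac12Ph+Q(h)\) with \(Q(0)=0\) and \(DQ(0)=0\). On each rescaled ball, \(\Phi\) is a smooth function of the two-jet of \(h\), with uniform bounds. Since \(u\le C\ell^{1/2}\), this gives
\[\|Q(h)-Q(h')\|_\Y\le C\ell^{1/2}\big(\|h\|_\X+\|h'\|_\X\big)\|h-h'\|_\X\]
whenever \(\|h\|_\X,\|h'\|_\X\le c\ell^{-1/2}\).

Consider the map \(h\mapsto-2P^{-1}(\Phi(0)+Q(h))\). By Lemma~\ref{Lemma:Error} and Theorem~\ref{Thm:Linear}, the image of \(0\) has norm at most \(C_3\ell^{\gamma-3/4}=C_3\ell^{-13/20}\). On the ball of twice this radius, the Lipschitz constant is at most \(C\ell^{2\gamma-1/4}=C\ell^{-1/20}\). So there is a fixed point \(h\), and \(\Phi(h)=0\). Note that
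\begin{equation}\label{Eq:Small}
\sup_p|h|_{2,\alpha;p}\le C\ell^{-3/20}.
\end{equation}
Thus \(\hat g\) is a metric, and it is smooth by elliptic regularity.

We must show that \(\zeta=\beta_{g_\ell}h\) vanishes. Apply the Bianchi operator of \(\hat g\) to \(\Ric(\hat g)=-n\hat g-\delta^*\zeta\). By \eqref{Eq:Identities}, with all operators now those of \(\hat g\),
\[\nabla^*\nabla\zeta+n\zeta+(\delta^*\zeta)(\zeta)=0.\]
Hence \(\mathcal D|\zeta|\le0\) wherever \(\zeta\neq0\), where \(\mathcal D=-\Delta_{\hat g}+n-|\delta^*\zeta|\). On the other hand, Lemma~\ref{Lemma:Barrier}(1) gives \(w\le C\ell^\gamma\mu\) and
\[|\delta^*\zeta|\,w+|(\Delta_{\hat g}-\Delta_{g_\ell})w|\le C\|h\|_\X\,\sigma^{-2}uw\le C\ell^{-1/20}\sigma^{-2}\mu.\]
So \(\mathcal Dw>0\) by Lemma~\ref{Lemma:Barrier}(3).

The quotient \(|\zeta|/w\) tends to zero at infinity. If \(\zeta\not\equiv0\), it attains a positive maximum \(\kappa\) at some point. There \(|\zeta|-\kappa w\) attains its maximum value zero, so \(\mathcal D(|\zeta|-\kappa w)\geq0\). This contradicts \(\mathcal D|\zeta|\le0<\mathcal Dw\).
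\end{proof}
\end{theorem}

\subsection{Topology and asymptotics}\label{Subsection:Proofs}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
The metric \(\hat g\) is invariant under the translations and the reflection of \(t\). It therefore has the form \(N^2dt^2+g\), where \(N>0\) and \(g\) are defined on the slice \(\{t=0\}\). Let \(\widetilde M\) be the cover of this slice in which \(x\) ranges over \(\R^{n-3}\). It is obtained from \((\R/b\Z)\times\R^2\times\R^{n-3}\) by surgery on the circles \(\{z=0,\ x=x_0\}\), \(x_0\in\lambda\Lambda\).

The translations of the \((\phi,\theta)\)-plane act on \(\widetilde M\) through the two-torus in \(\G\) that translates \(\theta\) and rotates \(z\). The vectors \(\lambda e_1\) and \(\lambda e_2\) act trivially. Each element of \(\lambda\Gamma\) is the sum of such a translation and a translation of \(x\) by an element of \(\lambda\Lambda_0\subset\lambda\Lambda\). Hence \(\lambda\Gamma\) acts on \(\widetilde M\) preserving \(g\) and \(N\). The induced action of \(\Gamma/(\Z e_1+\Z e_2)\cong\Lambda_0\) is free and proper, as one sees from its effect on \(x\). Let \(M\) be the quotient.

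The manifold \(M\) is obtained from the AdS soliton associated to \(e\) by surgery on \([\Lambda:\Lambda_0]=k\) parallel circles, and \((M,g,N)\) is a static soliton. Near infinity, \(h\) and its first two covariant derivatives are \(O(r^{1-n})\). Since \(n-1>2\), the metric \(N^{-2}g\) has a \(C^2\) extension to the boundary in the coordinate \(1/r\), and it induces \(\lambda^2g_T\) there. Multiplying \(N\) by the constant \(\lambda\) makes the conformal infinity exactly \(T\).

The surgeries have codimension \(d\geq3\) and kill the class of \(e_1\). So \(\pi_1(M)=\Gamma/(\Z e_1+\Z e_2)\cong\Z^{n-3}\), whereas an AdS soliton has fundamental group \(\Z^{n-2}\). The circle action that translates \(\theta\) at fixed \(z\) descends to \(M\), and its fixed set consists of \(k\) spheres \(B_1,\dots,B_k\) of codimension two. For \(i<k\), take an arc in the orbit space that joins \(B_i\) to \(B_k\) and otherwise consists of free orbits. Its preimage is a two-sphere that meets \(B_i\) and \(B_k\) once, transversally, and misses the other \(B_j\). Therefore \(b_2(M)\ge k-1\).

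Finally, \eqref{Eq:Small} shows that \(\sup_M|\Rm(g)|\asymp\eps^{-2}\asymp\ell^4\). So infinitely many isometry classes occur as \(\ell\to\infty\).
\end{proof}

Up to a positive constant, the mass of a static soliton is given by the flux
\[m=-\lim_{r_1\to\infty}\int_{\{r=r_1\}}E(\nabla N,\nu),\qquad E=\Ric(g)+(n-1)g,\]
where \(\nu\) is the outward unit normal; compare \cite{Herzlich}. We take this as the definition.

\begin{proof}[Proof of Theorem~\ref{Thm:Asymptotics}]
We keep the normalisation of \(N\) given by \(\hat g\). On \(\{R\geq\ell^{-1}\}\) we have \(g_\ell=\bar g\) and \(u=r^{1-n}\). So \(|\hat g-\bar g|\le C\ell^{-13/20}r^{1-n}\) there, which gives (1). Statement (2) follows from \eqref{Eq:Small}.

Along a geodesic of \(-N^2dt^2+g\), both \(N^2\dot t\) and the Lorentzian norm of the velocity are constant. Since \(N\) is bounded below by a positive constant, \(\dot t\) and the \(g\)-speed of the projection to \(M\) are bounded. As \(g\) is complete, the geodesic is defined for all time.

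Equation \eqref{Eq:Einstein} says that \(\Hess N=N(E+g)\) and \(\Delta N=nN\). So \(E\) is trace-free, and hence divergence-free by the Bianchi identity. Thus \(\dive(E(\nabla N))=N|E|^2\). This function is integrable, since \(|E|=O(r^{1-n})\), and so \(m=-\int_MN|E|^2\). The tensor \(E\) of the AdS soliton does not vanish identically on \(\{R=1\}\), and \(h\to0\) in \(C^2\) near that set. Hence \(m<0\).
\end{proof}

\appendix

\section{The Linearised Equation on the AdS Soliton}\label{Appendix:AdS}

Here we prove Proposition~\ref{Prop:AdS}. The argument is of the same kind as the analysis of invariant deformations in \cite{Anderson,Bamler}.

The one-form \(\beta h\) decays and satisfies \((\nabla^*\nabla+n)\beta h=0\), so it vanishes by the maximum principle. By \eqref{Eq:Identities}, \(h\) solves the linearisation of \eqref{Eq:Einstein}. Let
\[X=f(R)\,\partial_R,\qquad f(R)=\frac12\int_0^Rh(\partial_R,\partial_R).\]
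This is a smooth vector field, and \(f\) has a limit \(f_\infty\) at infinity. By the symmetries of \(h\), the tensor \(\tilde h=h-\Lie_X\bar g\) satisfies \(\tilde h(\partial_R,\cdot)=0\). So, writing \(\bar g=dR^2+g_R\), we have \(\tilde h=2g_R(K\cdot,\cdot)\) for a matrix-valued function \(K(R)\).

The level sets of \(R\) are flat, and their shape operator \(A=\frac12g_R^{-1}g_R'\) satisfies \(A'+(\tr A)A=nI\), with \(\tr A=n\coth(nR)\). The variation of \(A\) is \(B=K'+2[A,K]\), and it satisfies
\[B'+n\coth(nR)\,B+(\tr B)A=0.\]
Taking the trace shows that \(\sinh^2(nR)\tr B\) is constant. As \(\tr B=(\tr K)'\) is bounded near \(R=0\), we get \(\tr B=0\). Consequently,
\begin{equation}\label{Eq:Conserved}
\big(\sinh(nR)\,B\big)'=0.
\end{equation}

The matrix \(A\) is a multiple of the identity on the \((t,\theta,x)\)-block. So \eqref{Eq:Conserved} splits into an equation for the part \(K_0\) of \(K\) that preserves this block and the \(\phi\)-direction, and a second order scalar ODE for \(\tilde h(\partial_\phi,\partial_\theta)\). The other entries vanish by symmetry.

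The scalar ODE has the two independent solutions \(F\) and \(r^2\), which come from linear changes of the coordinates \(\phi\) and \(\theta\). Since \(\partial_\phi\) vanishes at \(R=0\), we have \(\tilde h(\partial_\phi,\partial_\theta)=c_1F\) for a constant \(c_1\). In an orthonormal frame this entry tends to \(c_1\) at infinity. It is also an entry of \(h\), so \(c_1=0\).

For the other part, \(\sinh(nR)K_0'\) is constant. Since \(K_0\) is bounded near \(R=0\), it is constant. Smoothness of \(\tilde h\) at \(R=0\), together with \(\tilde h(\partial_R,\partial_R)=0\), forces the \(\phi\phi\)-entry of \(K_0\) to vanish. At infinity \(A\to I\) and \(h\to0\), so \(K_0+f_\infty I=0\). Therefore \(f_\infty=0\) and \(K_0=0\).

We conclude that \(h=\Lie_X\bar g\) with \(|X|\to0\). Now \(\beta h=0\) reads \((\nabla^*\nabla+n)X=0\), and so \(X=0\). \qed

\section{The Linearised Equation on the Bubble}\label{Appendix:Schwarzschild}

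Let \(h\) be as in Proposition~\ref{Prop:Schwarzschild}. We first show that \(h\) is a Lie derivative of \(g_S\), and then that it vanishes.

We have \(-\Delta|h|\le C\rho^{-d}|h|\). By \eqref{Eq:BubbleBarrier}, \(\rho^{-p}\) is a strict supersolution of this inequality for large \(\rho\) whenever \(0<p<d-2\). Take \(p=\frac34(d-2)\), compare \(|h|\) with \(C\rho^{-p}+\eta\rho^{-1/4}\), and let \(\eta\to0\). Together with interior estimates, this gives
\begin{equation}\label{Eq:Decay}
|\nabla^jh|=O(\rho^{-p-j}),\qquad p=\tfrac34(d-2)>\tfrac12 .
\end{equation}
The one-form \(\beta h\) decays and satisfies \(\nabla^*\nabla\beta h=0\). So \(\beta h=0\), and \(D\Ric(h)=0\).

Let \(\Sigma\) be the quotient of \(S\) by the translations of \(\tau\). It is a manifold with boundary \(\{\rho=1\}\). Write \(g_S=V^2d\tau^2+g_\Sigma\), where \(V=\sqrt U\).

\begin{lemma}\label{Lemma:Gauge}
On \(\{\rho>1\}\) we have \(h=\Lie_Xg_S\), for a \(\tau\)-invariant vector field \(X\) that is bounded near \(\{\rho=1\}\).
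\begin{proof}
The parts of \(h\) that are odd and even under \(\tau\mapsto-\tau\) can be treated separately.

\emph{The odd part.} This is the variation of \(V^2(d\tau+\eta\mathcal A)^2+g_\Sigma\) at \(\eta=0\), where \(\mathcal A\) is a one-form on \(\Sigma\), smooth up to the boundary. The linearised equation is \(d(V^3{*d\mathcal A})=0\). Pair it with \(\mathcal A\) and integrate by parts. There is no contribution from \(\partial\Sigma\), where \(V=0\). By \eqref{Eq:Decay}, the contribution at infinity is \(O(\rho^{d-2-2p})\), which tends to zero. So \(d\mathcal A=0\). As \(\Sigma\) is simply connected, \(\mathcal A=dq\), and the odd part is \(\Lie_{q\partial_\tau}g_S\).

\emph{The even part.} This is a variation \((\dot g_\Sigma,\dot V)\), smooth up to \(\partial\Sigma\) and with \(\dot V=0\) there. It solves the linearisation of the static equations \(V\Ric=\Hess V\), \(\Delta V=0\). Let \(v_1,v_2\) be the unit vectors in the radial and \(\tau\) directions. Then \(\dot V=\frac12Vh(v_2,v_2)\), so along \(\partial\Sigma\) the variation of \(|\nabla V|^2\) is
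\begin{equation}\label{Eq:SurfaceGravity}
|\nabla V|^2\big(h(v_2,v_2)-h(v_1,v_1)\big)=0.
\end{equation}
It vanishes because \(h\) is smooth on \(S\) and invariant under the rotations of \(\R^2\).

Put \(m=d-2\) and, following \cite{AM}, set
\[\tilde g=(1-V^2)^{2/m}g_\Sigma,\qquad f=\log\frac{1+V}{1-V}.\]
With all operators taken with respect to \(\tilde g\), the static equations become
\begin{equation}\label{Eq:Cylinder}
\Delta f=0,\qquad\Ric=\coth(f)\Hess f-\frac1m\,df^2+\frac1m|\nabla f|^2\tilde g .
\end{equation}
For \(g_S\) itself, we obtain the half-cylinder \(\tilde g=ds^2+g_1\), \(s\geq0\), with \(f=ms\). Here \(ds=d\rho/(\rho V)\), so \(\rho\asymp e^s\). Since \(1-V^2=\rho^{-m}\) and \(h\) decays, the variations of \(\tilde g\) and \(f\) are \(o(e^{ms})\), and so are their derivatives.

Subtract from these variations the Lie derivative along \((\dot f/m)\partial_s+Y\). Here \(Y\) is tangent to the spheres, and is chosen by an integration in \(s\) so as to remove the mixed components. After this, \(f\) does not vary, and the variation of \(\tilde g\) has the form
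\[2\psi\,ds^2+\kappa(s),\]
where \(\kappa(s)\) is a symmetric two-tensor on \(S^{d-1}\). The function \(\psi\) does not depend on \(Y\), and is \(o(e^{ms})\). The variation of \(|\nabla f|^2\) is \(-2m^2\psi\), so \(\psi=0\) on \(\{s=0\}\) by \eqref{Eq:SurfaceGravity}. Using primes for \(\partial_s\), and the operators of \(g_1\), the linearisation of \eqref{Eq:Cylinder} is
\begin{subequations}
\begin{align}
\label{Eq:Lin(a)}\tr\kappa'&=2\psi',\\
\label{Eq:Lin(b)}\psi''-m\coth(ms)\,\psi'+\Delta\psi&=0,\\
\label{Eq:Lin(c)}\dive\kappa'-d\tr\kappa'&=-2m\coth(ms)\,d\psi,\\
\label{Eq:Lin(d)}\kappa''+m\coth(ms)\,\kappa'&=2\big(D\Ric(\kappa)-m\kappa\big)-2\Hess\psi+4m\psi g_1.
\end{align}
\end{subequations}
The first line comes from \(\Delta f=0\). The other three are the normal, mixed and tangential parts of the second equation, and we have used \eqref{Eq:Lin(a)} to simplify \eqref{Eq:Lin(b)}.

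The function \(\cosh(ms)-1\) solves \eqref{Eq:Lin(b)}. By the maximum principle, \(|\psi|\le\eta(\cosh(ms)-1)\) for every \(\eta>0\). So \(\psi=0\). Equations \eqref{Eq:Lin(a)} and \eqref{Eq:Lin(c)} now say that \(\kappa'\) is trace-free and divergence-free. Hence the \(L^2\)-orthogonal decomposition of \(\kappa\) reads
\[\kappa(s)=\kappa_T(s)+\Lie_Zg_1+\varphi g_1,\]
where \(\kappa_T\) is trace-free and divergence-free, and \(Z\) and \(\varphi\) do not depend on \(s\). Equation \eqref{Eq:Lin(d)} splits accordingly into
\[\kappa_T''+m\coth(ms)\,\kappa_T'=(\nabla^*\nabla+2)\kappa_T,\qquad D\Ric(\varphi g_1)=m\varphi g_1 .\]

The first equation shows that \(\sinh(ms)\,\partial_s\|\kappa_T\|_{L^2}^2\) is non-decreasing. It vanishes at \(s=0\), so \(\|\kappa_T\|_{L^2}\) is non-decreasing. However, neither the change of gauge nor the variation of the conformal factor contributes to \(\kappa_T\). So \(\kappa_T\) is an \(L^2\)-projection of the restriction of \(\rho^{-2}h\) to the spheres, and it tends to zero. Thus \(\kappa_T=0\).

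The trace of the second equation is \(\Delta\varphi=-(m+1)\varphi\). So \(\varphi\) is a first spherical harmonic, and \(\varphi g_1=-\Hess\varphi\) is a Lie derivative as well.

We have shown that the variation of \((\tilde g,f)\), and hence that of \((g_\Sigma,V)\), is the Lie derivative along a vector field that is smooth up to \(\partial\Sigma\).
\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop:Schwarzschild}]
Let \(X\) be given by Lemma~\ref{Lemma:Gauge}. By averaging, we may assume that it is invariant under the antipodal map. Since \(\beta h=0\), we have \(\nabla^*\nabla X=0\) on \(\{\rho>1\}\). As \(X\) is bounded near the codimension-two set \(\{\rho=1\}\), it extends to a smooth solution on \(S\).

The equation \(\Lie_Xg_S=h\) expresses \(\nabla^2X\) linearly in terms of \(\nabla h\) and \(\Rm\otimes X\). Therefore
\[|\nabla^2X|\le C\rho^{-d}|X|+C\rho^{-3/2}.\]
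Since \(d\ge3\), Gronwall's inequality along radial geodesics gives \(|\nabla X|=O(1)\) and \(|X|=O(\rho)\). Hence \(|\nabla^2X|=O(\rho^{-3/2})\).

Use coordinates \((\tau,\xi)\) on the end of \(S\), now with \(|\xi|=\rho\). In these, \(g_S\) is Euclidean up to \(O(\rho^{2-d})\). The matrix \(\partial X\) converges to a constant matrix, with error \(O(\rho^{-1/2})\). The limit is skew-symmetric because \(h\to0\), and it involves only the \(\xi\)-directions because \(\partial_\tau X=0\). It is thus the derivative of a rotation of \(S^{d-1}\), which is a Killing field invariant under the antipodal map. After subtracting this field, \(|\partial^jX|=O(\rho^{1/2-j})\) for \(j\le2\).

The Euclidean Laplacian of each component of \(X\) is now \(O(\rho^{1/2-d})\). Since these components grow sublinearly, each is a constant plus \(O(\rho^{5/2-d})\). The \(\xi\)-components are odd, so their constants vanish. The remaining constant is removed by subtracting a multiple of the Killing field \(\partial_\tau\). Then \(|X|^2\) is subharmonic and tends to zero. So \(X=0\), and \(h=0\).
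\end{proof}

\end{document}
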